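\documentclass{article}
\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ssm}{\smallsetminus}
\title{Cannon--Thurston maps, projections, \\ and wild limit sets in hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent If a one-ended hyperbolic subgroup of a hyperbolic group has a Cannon--Thurston map, then its limit set is a Peano continuum. We show that in general such limit sets are topologically universal. For every $d$, every non-elementary hyperbolic group embeds in a hyperbolic group so that every path connected continuum of dimension at most $d$ occurs as a path component of its limit set. In particular, the limit set of a closed surface subgroup need be neither locally connected nor path connected. The proof rests on a characterization of the sets that arise by projecting a finitely generated subgroup to a quasiconvex subgroup. Up to bounded error, they are exactly the coarsely connected, recursively enumerable sets.

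\medskip \noindent \textbf{2020 Mathematics Subject Classification: 20F67, 20F06, 54F15}
\end{abstract}

\section{Introduction} \label{intro}

A discrete group of isometries of $\HH^3$ leaves a trace on the sphere at infinity, its limit set. When the group is geometrically infinite, the main way to study this set is to parametrize it by the boundary of the group. Cannon \& Thurston did this for the fiber subgroup of a closed fibered hyperbolic $3$-manifold, and obtained a sphere-filling curve \cite{CT}. Mj did it for surface Kleinian groups, and deduced that every connected limit set of a finitely generated Kleinian group is locally connected \cite{Mj}.

The same circle of ideas makes sense for a hyperbolic subgroup $H$ of a (Gromov-)hyperbolic group $G$. The \emph{limit set} $\Lambda(H)$ is the set of points of $\partial G$ at which $H$ accumulates. A \emph{Cannon--Thurston map} is a continuous extension $H \cup \partial H \to G \cup \partial G$ of the inclusion. It carries $\partial H$ onto $\Lambda(H)$. Mj (then Mitra) proved that the map exists for infinite normal subgroups, and for vertex groups of suitable graphs of groups \cite{Mit1, Mit2}. Baker \& Riley \cite{BR2} proved that it exists for the hyperbolic hydra of \cite{BDR}, whose distortion is Ackermannian. They also showed that heavy distortion forces a very poor modulus of continuity.

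However wild the map may be, its image is tame. If $H$ is one-ended, then $\partial H$ is a \emph{Peano continuum}: it is compact, metrizable, connected and locally connected \cite{BM, Bow1, Swa}. This property passes to continuous Hausdorff images, and it implies path connectedness \cite[Chapter VIII]{Nad}. So if a Cannon--Thurston map exists, then $\Lambda(H)$ is locally connected and path connected.

The map need not exist. Baker \& Riley gave the first example \cite{BR1}, and Matsuda \& Oguni extended it to every non-elementary $H$ \cite{MO}. Halder, Mj \& Sardar found further examples, in which every geodesic ray of $H$ nevertheless converges in $\partial G$ \cite{HMS}. Recently Dular \cite{Dul} and Ray \cite{Ray} realized examples inside convex cocompact groups of isometries of real hyperbolic spaces. These results rule out one particular parametrization of $\Lambda(H)$. They leave open whether the set itself is tame, that is, whether Mj's local connectivity theorem holds for hyperbolic subgroups of hyperbolic groups. We know of no earlier counterexample in this setting.

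In this article we show that it fails as badly as it can. A \emph{continuum} is a non-empty compact connected metrizable space, and it is \emph{non-degenerate} if it has more than one point. We will prove in Section~\ref{wildness}:

\begin{thm} \label{main}
Let $H$ be a non-elementary hyperbolic group and let $d \geq 1$. There is a hyperbolic group $G$ containing $H$ such that every non-degenerate continuum of dimension at most $d$ is homeomorphic to a union of path components of $\Lambda(H) \subseteq \partial G$. In particular, every path connected continuum of dimension at most $d$ is homeomorphic to a path component of $\Lambda(H)$.
\end{thm}

One group $G$ serves for all these continua at once. A bound on the dimension is necessary, because $\partial G$ is finite-dimensional.

\begin{cor} \label{not lc}
Every one-ended hyperbolic group $H$, for instance a closed hyperbolic surface group, embeds in a hyperbolic group so that $\Lambda(H)$ is connected but neither locally connected nor path connected. Moreover:
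\begin{enumerate}
\item $\Lambda(H)$ has $2^{\aleph_0}$ pairwise non-homeomorphic path components;
\item there is no continuous surjection $\partial H \to \Lambda(H)$, equivariant or not;
\item $\Lambda(H)$ is not homeomorphic to the boundary of any hyperbolic group.
\end{enumerate}
\end{cor}

The last item may be compared with I.~Kapovich's example of a finitely presented subgroup whose limit set is not the limit set of a quasiconvex subgroup \cite{Kap}.

We control $\Lambda(H)$ by controlling how $H$ looks from a quasiconvex subgroup $P \leq G$. Let $\pi : G \to P$ be a nearest-point projection. A subset of $P$ is \emph{coarsely connected} if, for some $R$, any two of its points are joined by a chain of its points with steps of length at most $R$. It is \emph{recursively enumerable} if the set of words representing its elements is. For finitely generated $H$, the set $\pi(H)$ has both properties. We will prove in Section~\ref{prescribing} that there is no other constraint.

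\begin{thm} \label{projection thm}
For a non-empty subset $\Sigma$ of a hyperbolic group $P$, the following are equivalent.
\begin{enumerate}
\item[(a)] $\Sigma$ is at finite Hausdorff distance from a coarsely connected, recursively enumerable subset of $P$.
\item[(b)] There are a hyperbolic group $G$ containing $P$ as a quasiconvex subgroup, and a finitely generated $H \leq G$, such that $\pi(H)$ is at finite Hausdorff distance from $\Sigma$.
\item[(c)] The same holds with $H$ isomorphic to any prescribed non-elementary hyperbolic group.
\end{enumerate}
\end{thm}

To obtain Theorem~\ref{main}, we take $P$ to be a cocompact lattice acting on a real hyperbolic space. We let $\Sigma$ approach each of our continua in the way that the topologist's sine curve approaches its limiting segment.

To obtain Theorem~\ref{projection thm}, we draw the computations of a Turing machine in an infinite labelled graph which grows from six loops by finitely many local rules. Each rule becomes a defining relation, padded with a long word that can be read in the graph only where the rule applies. The padding makes the group hyperbolic. Each new edge is created exactly once, and this makes the subgroup carried by the graph free.

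Several ingredients have precedents. Padding relations to achieve small cancellation is due to Rips \cite{Rips}. It is used to distort non-normal free subgroups in \cite{BR1} and by Dani \& Riley \cite{DR}, who suggest that machines might be emulated in hyperbolic groups along these lines. Representing subgroups by labelled graphs is due to Stallings \cite{Sta}, and Lemma~\ref{geodesics} is a variant of the ``no missing shells'' arguments of small cancellation theory (see \cite{MW}). Recording a computation as an array governed by local rules is classical. Passing from a free subgroup to an arbitrary hyperbolic one by an amalgam is the method of \cite{MO}.

Our construction says nothing about subgroups of hyperbolic free-by-cyclic groups, the class to which the hydra belong. We have not determined which limit sets occur there.

\emph{The organization of this article.} Section~\ref{background} collects facts about limit sets and projections. In Section~\ref{rules} we turn graphs generated by local rules into free subgroups of hyperbolic groups. In Section~\ref{prescribing} we build such a graph from a Turing machine and prove Theorem~\ref{projection thm}. In Section~\ref{wildness} we prove Theorem~\ref{main} and Corollary~\ref{not lc}.

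\section{Hyperbolic groups, limit sets, and projections} \label{background}

We refer to \cite{BH} for general background. Let $G$ be a hyperbolic group with a word metric $d$. The space $\overline{G} = G \cup \partial G$ is compact and metrizable. If two sequences in $G$ converge to the same point of $\partial G$, then geodesics joining their corresponding terms eventually avoid every bounded set.

A quasiconvex subgroup $P \leq G$ is hyperbolic and undistorted, membership in it is decidable, and $\partial P$ is identified with $\Lambda(P)$. For $g \in G$, choose a point $\pi(g) \in P$ nearest to $g$. Thinness of geodesic triangles and quadrilaterals gives a constant $\kappa$ with the following standard properties.
\begin{enumerate}
\item[(P1)] Every geodesic from $g$ to a point of $P$ passes within $\kappa$ of $\pi(g)$.
\item[(P2)] If $d(\pi(g), \pi(g')) > \kappa$, then every geodesic from $g$ to $g'$ passes within $\kappa$ of $\pi(g)$ and within $\kappa$ of $\pi(g')$.
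\end{enumerate}
So any point of $P$ nearest to $g$ is within $2\kappa$ of $\pi(g)$, and $d(\pi(g), \pi(g')) \leq d(g,g') + 2\kappa$.

\begin{lemma} \label{same projection}
Suppose $P \leq G_0 \leq G$ and both $P$ and $G_0$ are quasiconvex in $G$. Then the projection $\pi_0 : G_0 \to P$ defined using a word metric on $G_0$ is at bounded distance from $\pi|_{G_0}$.
\end{lemma}

\begin{proof}
Let $g \in G_0$. By (P1) in $G_0$ and stability of quasi-geodesics, a $G$-geodesic from $g$ to $\pi(g)$ contains a point $g'$ within a uniform distance $\kappa'$ of $\pi_0(g)$. As $\pi(g)$ is also a point of $P$ nearest to $g'$, we have $d(g', \pi(g)) \leq \kappa'$. Hence $d(\pi(g), \pi_0(g)) \leq 2 \kappa'$.
\end{proof}

In particular, up to bounded error $\pi$ does not depend on the generating set. The next lemma extends $\pi$ to a limit set.

\begin{lemma} \label{extension}
Let $P$ be quasiconvex in $G$ and let $H \leq G$. Then $\Lambda(H) \cap \partial P$ is the set of points of $\partial P$ at which $\pi(H)$ accumulates. Moreover, there is a map $\pi : \Lambda(H) \to \pi(H) \cup \partial P$ such that
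\begin{enumerate}
\item[(i)] $\pi$ fixes each point of $\Lambda(H) \cap \partial P$ and is continuous at each such point;
\item[(ii)] each $\xi \in \Lambda(H) \ssm \partial P$ has a neighborhood in $\Lambda(H)$ which $\pi$ maps into the closed $\kappa$-ball about $\pi(\xi) \in \pi(H)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first claim that, for $g_n \in G$ and $\xi \in \partial P$,
\begin{equation} \label{converge}
g_n \to \xi \quad \Longleftrightarrow \quad \pi(g_n) \to \xi.
\end{equation}
If $\pi(g_n) \to \xi$, then $g_n \to \xi$, because geodesics from $1$ to $g_n$ pass within $\kappa$ of $\pi(g_n)$. Conversely, suppose $g_n \to \xi$, and take $p_n \in P$ with $p_n \to \xi$. Geodesics from $g_n$ to $p_n$ eventually avoid every bounded set, so $d(1,\pi(g_n)) \to \infty$ by (P1). By the implication already proved, $\xi$ is the only accumulation point of $(\pi(g_n))$. This proves \eqref{converge}, and with it the first assertion.

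For $\xi \in \Lambda(H) \ssm \partial P$, choose $h_n \in H$ with $h_n \to \xi$. The sequence $(\pi(h_n))$ is bounded by \eqref{converge}. Let $\pi(\xi)$ be a value that it takes infinitely often. Thus $\xi$ is a limit of elements of $H$ projecting to $\pi(\xi)$. For $\xi \in \Lambda(H) \cap \partial P$, put $\pi(\xi) = \xi$.

For (i), suppose $\xi_n \in \Lambda(H) \ssm \partial P$ converge to $\xi \in \partial P$. Choose $h_n \in H$ with $\pi(h_n) = \pi(\xi_n)$, so close to $\xi_n$ that $h_n \to \xi$. Then $\pi(\xi_n) \to \xi$ by \eqref{converge}.

For (ii), take an open neighborhood $O$ of $\xi$ in $\overline{G}$ that misses $\partial P$ and is so small that geodesics between points of $O \cap G$ avoid the closed $\kappa$-ball about $\pi(\xi)$. Some element of $O \cap G$ projects to $\pi(\xi)$. By (P2), all of $O \cap G$ projects into that ball, and hence so does $O \cap \Lambda(H)$.
\end{proof}

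\begin{lemma} \label{connected}
If $H \leq G$ is finitely generated and one-ended, then $\Lambda(H)$ is connected.
\end{lemma}

\begin{proof}
Choose generators so that the Cayley graph of $H$ is a subgraph of that of $G$. Let $X_n$ be the unbounded component of the complement of the $n$-ball in the Cayley graph of $H$. It contains all but finitely many elements of $H$. The closures of the $X_n$ in the compactified Cayley graph of $G$ are nested continua, and their intersection is $\Lambda(H)$.
\end{proof}

We will use the following results on relative hyperbolicity.
\begin{enumerate}
\item[(R1)] A group that is hyperbolic relative to a hyperbolic subgroup is hyperbolic, and that subgroup is quasiconvex \cite[Corollary 2.41 and Lemma 5.4]{Osin}.
\item[(R2)] If $B$ is hyperbolic, $D \leq B$ is almost malnormal and quasiconvex, and $A$ is a finitely generated group containing $D$, then $A *_D B$ is hyperbolic relative to $A$ (\cite[Theorem 7.11]{Bow2} and \cite[Theorem 0.1(2)]{Dah}).
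\item[(R3)] For every $m$, a non-elementary hyperbolic group has an almost malnormal quasiconvex subgroup $F_m \times E$, where $F_m$ is free of rank $m$ and $E$ is the maximal finite normal subgroup \cite[Theorems 2.24 and 4.31, Proposition 4.33]{DGO}.
\item[(R4)] Suppose $G$ is finitely generated and hyperbolic relative to $P$. Add all of $P$ to a finite generating set of $G$. On any geodesic in the resulting Cayley graph from $g$ to a point of $P$, the first vertex in $P$ is within a uniformly bounded $d$-distance of $\pi(g)$ \cite[Lemma 1.15(2)]{Sis}.
\end{enumerate}

\begin{lemma} \label{amalgam}
Let $G_0$ be a hyperbolic group with a quasiconvex subgroup $P$ and a free subgroup $F$ of finite rank. Let $H$ be a non-elementary hyperbolic group. Then there is a hyperbolic group $G$ containing $H$, and containing $G_0$ as a quasiconvex subgroup, in which $\pi(H)$ and $\pi(F)$ are at finite Hausdorff distance.
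\end{lemma}

\begin{proof}
Use (R3) to identify $F \times E$ with an almost malnormal quasiconvex subgroup of $H$, and put
$$G \ = \ H *_{F \times E} (G_0 \times E).$$
By (R2) and (R1), $G$ is hyperbolic and $G_0$ is quasiconvex. Choose a finite generating set for $G$ inside the union of the two factors. Each $g \in G$ determines an edge $g(F \times E)$ of the Bass--Serre tree, and adjacent elements determine equal or adjacent edges. So every path from $H$ to $G_0$ meets $F \times E$.

In particular, for $h \in H$, a geodesic from $h$ to $\pi(h)$ contains some $g \in F \times E$. Then $\pi(h)$ is a point of $P$ nearest to $g$, so it is at bounded distance from $\pi(F)$. Conversely, $F \subseteq H$.
\end{proof}

\section{Graphs generated by local rules} \label{rules}

Fix a hyperbolic group $P$ and a finite alphabet $\A$. Let $\Phi$ be the free product of $P$ and the infinite cyclic groups $\langle \ell \rangle$ for $\ell \in \A$. In this section a \emph{word} is a string of \emph{letters} from $\A^{\pm 1} \sqcup (P \ssm \{1\})$, and $|w|$ is the number of its letters. A word is \emph{reduced} if it has no subword $\ell \ell^{-1}$ and no two consecutive letters from $P$. Each element of $\Phi$ is represented by a unique reduced word.

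We suppose given a finite set of \emph{markers}. To each marker $q$ belong three \emph{marker letters} $a_q, b_q, c_q \in \A$, all of these being distinct.

\begin{defn}
A \emph{marked graph} is a directed graph $\Theta$, with edges labelled by $\A$ and with vertex set containing $P$, such that:
\begin{enumerate}
\item at each vertex there is at most one incoming and at most one outgoing edge with any given label;
\item marker letters label only loops at vertices outside $P$, and a vertex with a loop labelled by one of $a_q, b_q, c_q$ has all three (we then say it \emph{has marker $q$});
\item the graph $\Theta/P$ obtained by identifying the vertices in $P$ to one base point is connected.
\end{enumerate}
\end{defn}

Words are \emph{read} in $\Theta$ as follows. A letter $\ell \in \A$ follows an outgoing $\ell$-edge, and $\ell^{-1}$ follows an incoming one backwards. A letter $p \in P$ can be read only at a vertex $v \in P$, and it leads to $vp$. A word can be read in at most one way from a given vertex, and in at most one way to a given vertex. We write $v \cdot w$ for the vertex reached by reading $w$ from $v$. Reading $w$ traces an edge path in $\Theta/P$, to which the letters from $P$ contribute nothing. If $w$ can be read from $v$, then so can its reduced form, with the same endpoint and along a homotopic path.

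A \emph{loop word} is a word that can be read from $1 \in P$ and ends at $1$.

\begin{defn}
A \emph{rule} $\rho$ consists of a marker $q_0$, a possibly empty list of pairs $(\ell_1, q_1), \ldots, (\ell_k, q_k)$, and a word $V_\rho$. Here the $q_i$ are markers. The $\ell_i$ and the first and last letters of $V_\rho$ are non-marker letters in $\A^{\pm 1}$, and no two consecutive letters of $V_\rho$ lie in the same free factor of $\Phi$.

The rule \emph{fires} at a vertex $v$ if $v$ has marker $q_0$ and each $v \cdot \ell_i$ exists and has marker $q_i$. The pair $(\rho, v)$ is then a \emph{firing}. Its \emph{premises} are the edges read by the $\ell_i$ and the loops of these markers.
\end{defn}

\begin{defn} \label{generated}
A finite set of rules \emph{generates $\Theta$ from $m$ seeds} if there are a spanning tree of $\Theta/P$, a set of $m$ non-tree edges (the \emph{seeds}), and an assignment of ordinals (\emph{ranks}) to the non-tree edges, such that the following hold.
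\begin{enumerate}
\item For every firing $(\rho, v)$, the word $V_\rho$ can be read from $v$, and $v \cdot V_\rho = v$.
\item There is a bijection from the firings to the non-tree edges other than the seeds. We say that a firing \emph{creates} the corresponding edge.
\item If $(\rho, v)$ creates $e$, then the path reading $V_\rho$ from $v$ traverses $e$ exactly once, and $e$ is not a premise. All other non-tree edges on that path or among the premises have smaller rank than $e$.
\end{enumerate}
\end{defn}

Given a quotient of $\Phi$, call a word \emph{geodesic} if no shorter word represents the same element of the quotient.

\begin{prop} \label{hyperbolize}
Suppose a marked graph $\Theta$ is generated from $m$ seeds by a finite set of rules. Then $\Phi$ has a quotient $G_0$ with the following properties.
\begin{enumerate}
\item[(i)] $P$ embeds in $G_0$, and $G_0$ is hyperbolic relative to $P$. Every reduced word of length at most $5$ is geodesic.
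\item[(ii)] The elements of $G_0$ represented by loop words form a free subgroup $F$ of rank $m$.
\item[(iii)] Every geodesic word representing an element of $F$ is a loop word.
\end{enumerate}
\end{prop}

Here is the construction. A \emph{$q$-block} is a word $(a_q b_q)^j c_q$, and $j$ is its \emph{exponent}. A \emph{round} for a rule $\rho$ is a word
$$\beta_{q_0} \ \bigl(\ell_1 \, \beta_{q_1} \, \ell_1^{-1} \, \beta_{q_0}\bigr) \cdots \bigl(\ell_k \, \beta_{q_k} \, \ell_k^{-1} \, \beta_{q_0}\bigr),$$
in which each occurrence of $\beta_q$ stands for some $q$-block. The point of this definition is:
\begin{equation} \label{round}
\text{a round for $\rho$ can be read from $v$ if and only if $\rho$ fires at $v$, and it then ends at $v$.}
\end{equation}

Let $n$ be a large integer. For each rule $\rho$, let $W_\rho$ be a product of $n$ rounds for $\rho$. Choose the exponents of all the blocks in all the $W_\rho$ to be pairwise distinct and to lie in $[n, Ln]$, where $L$ depends only on the set of rules. Put
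$$r_\rho \ = \ V_\rho W_\rho, \qquad G_0 \ = \ \Phi / \langle\!\langle r_\rho \rangle\!\rangle.$$
By a \emph{relator} we mean a cyclic permutation of some $r_\rho^{\pm 1}$. Relators have length at least $2n^2$, whereas rounds have length $O(n)$. No two consecutive letters of a relator lie in the same free factor, so its length equals its free product length.

\begin{lemma} \label{greendlinger}
For $n$ large enough, every non-empty reduced word representing $1$ in $G_0$ has a subword $s$ which is a prefix of a relator $r$ with $|s| > \frac{9}{10} |r|$.
\end{lemma}

\begin{proof}
Consider a subword of a relator that contains a whole block (or the inverse of one) together with the letter on each side. It determines the exponent of that block, and so it determines $\rho$, the sign, and its own position in the cyclic word $r_\rho^{\pm 1}$. Thus a subword occurring in two different positions has length $O(n)$. After its first and last syllables are deleted, a piece in the sense of \cite[Section V.9]{LS} is such a subword. So for large $n$, the symmetrized closure of the $r_\rho$ satisfies $C'(1/100)$ over the free product $\Phi$.

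Greendlinger's lemma for free products \cite[Theorem V.9.3]{LS} says that under $C'(\lambda)$, with $\lambda \leq 1/6$, the normal form of a non-trivial element of the kernel contains more than a proportion $1 - 3\lambda$ of the syllables of a relator, consecutively. Discarding the two end syllables, if necessary, gives $s$.
\end{proof}

For each firing $(\rho,v)$, the word $r_\rho$ is read along a closed path at $v$, by \eqref{round} and Definition~\ref{generated}(1). Attach a $2$-cell to $\Theta/P$ along this path. Let $Y$ be the resulting complex.

\begin{lemma} \label{closing}
For $n$ large enough, the following holds. Suppose a prefix $s$ of a relator $r$, with $|s| \geq |r|/4$, can be read from a vertex $v'$. Then $r$ can be read from $v'$ along a closed path, and this path is null-homotopic in $Y$.
\end{lemma}

\begin{proof}
Say $r$ is a cyclic permutation of $r_\rho^{\pm 1}$. For large $n$, the word $s$ contains one of the rounds of $W_\rho$, or its inverse. By \eqref{round}, this round is read from some vertex $v$ at which $\rho$ fires. In the boundary path of the $2$-cell for $(\rho, v)$, that same round is also read from $v$. Reading is deterministic in both directions, so the given path reading $s$ is a subpath of this cyclic boundary path, suitably oriented.
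\end{proof}

Fix $n$ so that both lemmas hold and all relators have length at least $100$.

\begin{lemma} \label{geodesics}
Let $w$ be a loop word, and let $\gamma$ be a geodesic word representing the same element of $G_0$. Then $\gamma$ is a loop word, and the loops traced by $w$ and $\gamma$ are homotopic in $Y$.
\end{lemma}

\begin{proof}
We induct on the length of the reduced form of $w \gamma^{-1}$. We may assume $w$ is reduced, and $\gamma$ is reduced because it is geodesic. If the reduced form of $w\gamma^{-1}$ is empty, then $w = \gamma$.

Otherwise it is $w_1 \, p \, \gamma_1^{-1}$, where $w_1$ and $\gamma_1$ are prefixes of $w$ and $\gamma$, and $p$ is empty or is one letter from $P$. By Lemma~\ref{greendlinger} it can also be written $w' s w''$, where $r = st$ is a relator and $|s| > \frac{9}{10}|r|$. The part of $s$ lying in $\gamma_1^{-1}$ is geodesic, so it has length at most $|r|/2$. Hence a prefix of $s$ of length at least $\frac{2}{5}|r| - 1 \geq |r|/4$ lies in $w_1$.

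By Lemma~\ref{closing}, $r$ can be read from the vertex $1 \cdot w'$ along a closed path that is null-homotopic in $Y$. Insert $r^{-1}$ into $w$ after its prefix $w'$. The result is a loop word $w^*$ which represents the same element of $G_0$ and traces a homotopic loop. In $\Phi$ we have
$$w^* \gamma^{-1} \ = \ w' r^{-1} s w'' \ = \ w' t^{-1} w''.$$
Since $|t| < |s|$, the induction hypothesis applies to $w^*$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{hyperbolize}]
By Lemma~\ref{greendlinger}, no non-empty reduced word of length at most $10$ represents $1$ in $G_0$. So $P$ embeds, and reduced words of length at most $5$ are geodesic. The same lemma shows, by Dehn's algorithm, that a word $w$ representing $1$ in $G_0$ equals in $\Phi$ a product of at most $|w|$ conjugates of relators. This linear relative isoperimetric inequality is the definition of relative hyperbolicity in \cite{Osin}. So (i) holds. Part (iii) is contained in Lemma~\ref{geodesics}.

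For (ii), put $\nu(v) = v$ if $v \in P$, and $\nu(v) = 1$ for all other vertices. Assign to an edge from $v$ to $v'$ labelled $\ell$ the element $\nu(v) \, \ell \, \nu(v')^{-1}$. This defines a homomorphism $\pi_1(\Theta/P) \to \Phi$, which sends the loop traced by a loop word to the element that the word represents. Every based loop in $\Theta/P$ is traced by a loop word: insert a letter from $P$, where needed, at each visit to the base point. Boundaries of $2$-cells map to conjugates of relators, so we get a surjection $\pi_1 Y \to F$. It is injective by Lemma~\ref{geodesics}, applied with $\gamma$ empty.

Finally, $\pi_1 Y$ has a presentation with one generator for each non-tree edge and one relation for each firing. The path reading $W_\rho$ uses only premises. So by Definition~\ref{generated}(3), the relation for a firing expresses the edge it creates as a word in edges of smaller rank. Each edge other than a seed is so expressed exactly once. By transfinite recursion on rank, every map from the seeds to a group extends uniquely to a homomorphism from $\pi_1 Y$. Thus $\pi_1 Y$ is free on the seeds.
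\end{proof}

\section{Prescribing the projection of a subgroup} \label{prescribing}

Let $P$ be a hyperbolic group, and let $\Sigma \subseteq P$ be coarsely connected and recursively enumerable, with $1 \in \Sigma$. Choose a finite symmetric generating set $S \subseteq P \ssm \{1\}$ so large that $\Sigma$ spans a connected subgraph of the Cayley graph. Let $S^*$ be the set of strings on $S$, with empty string $\varnothing$. Write $\overline{w}$ for the element of $P$ represented by $w \in S^*$.

\begin{lemma} \label{tree}
There is a recursively enumerable, prefix-closed set $T \subseteq S^*$ which $w \mapsto \overline{w}$ maps bijectively to $\Sigma$.
\end{lemma}

\begin{proof}
Assign $\varnothing$ to $1$, and start listing $\Sigma$. At step $j$, go through the first $j$ listed elements. If such an element $g$ has no string yet, and $g = \overline{w}s$ for some $s \in S$ and some string $w$ already assigned, then assign one such $ws$ to $g$. This is effective, because $P$ has solvable word problem. By induction on the distance from $1$ within $\Sigma$, every element of $\Sigma$ eventually receives a string.
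\end{proof}

Take a deterministic Turing machine, with one tape bounded on the left, that accepts exactly the reversals of the strings in $T$. Arrange that it accepts at the leftmost cell, after at least one step, and then passes to an idle state forever. Record its successive configurations as the rows of an array. Each entry holds the content of a cell, the state if the head is there, and flags telling whether the entry is in row $0$ or in column $0$.

This gives a finite set $Q$ of \emph{symbols}, subsets $I = S \sqcup \{ \vdash, \square \}$ and $Q_0$ with $I \cap Q_0 = \{\vdash\}$, and a symbol $\checkmark \in Q_0 \ssm I$. It also gives functions $\delta: Q^3 \to Q$ and $\delta_0 : Q^2 \to Q$, and for each $w = s_1 \cdots s_m \in S^*$ an array $q_w(i,t) \in Q$, where $i, t \geq 0$. These have the following properties.
\begin{enumerate}
\item[(A1)] Row $t=0$ reads $\vdash s_m \cdots s_1 \, \square \, \square \cdots$.
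\item[(A2)] $q_w(i,t) \in I$ exactly when $t = 0$, and $q_w(i,t) \in Q_0$ exactly when $i=0$.
\item[(A3)] $q_w(0,t+1) = \delta_0(q_w(0,t), q_w(1,t))$, and for $i \geq 1$,
$$q_w(i,t+1) \ = \ \delta(q_w(i-1,t), \, q_w(i,t), \, q_w(i+1,t)).$$
\item[(A4)] If $w \in T$, then $\checkmark$ occurs exactly once in the array, at a position $(0,t_w)$ with $t_w \geq 1$. If $w \notin T$, it does not occur.
\end{enumerate}

We now define a marked graph $\Theta$. The markers are the symbols in $Q$ and two more, $\circ$ and $\star$. The non-marker letters of $\A$ are $x$, $u$, $z$, and a letter $\hat{s}$ for each $s \in S$. The vertices are the elements of $P$ and the triples $[w,i,t]$ with $w \in S^*$ and $i,t \geq 0$. The edges with non-marker labels are
\begin{align*}
[w,i,t] & \xrightarrow{\ x\ } [w,i+1,t], & [w,i,t] & \xrightarrow{\ u\ } [w,i,t+1], \\
[w,i,0] & \xrightarrow{\ \hat{s}\ } [ws,i,0], & [w,0,0] & \xrightarrow{\ z\ } \overline{w} \quad \text{ for } w \in T.
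\end{align*}
The vertex $[w,i,t]$ has marker $q_w(i,t)$. In addition, each $[\varnothing, i, 0]$ has marker $\circ$, and $[w,0,t]$ has marker $\star$ when $w \in T$ and $t < t_w$. There are no other markers. No two $z$-edges end at the same vertex, by Lemma~\ref{tree}, so $\Theta$ is a marked graph.

Informally, $\Theta$ runs the machine on every input at once. The marker $\star$ carries the news of acceptance back to time $0$, where it permits a $z$-edge to be attached to $P$.

\begin{lemma} \label{machine}
$\Theta$ is generated from six seeds by a finite set of rules.
\end{lemma}

\begin{proof}
The spanning tree of $\Theta/P$ consists of the $\hat{s}$-edges with $i=0$, the $x$-edges with $t=0$, all the $u$-edges, and the $z$-edge at $[\varnothing,0,0]$. The seeds are the loops of the two markers $\circ$ and $\vdash$ at $[\varnothing,0,0]$.

The rules are listed below. Each line stands for one rule, or a few, for every choice of $s \in S$ and $q, q', q'' \in Q$ that it mentions. An entry ``marker $q$ at $v \cdot y$'' stands for three rules, with words $y a_q y^{-1}$, $y b_q y^{-1}$ and $y c_q y^{-1}$, which create the three loops of that marker.

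\begin{center}
\begin{tabular}{rll}
 & fires at $v$ when there is & creates \\ \hline
1. & $\circ$ at $v$ & markers $\circ$ and $\square$ at $v \cdot x$ \\
2. & $\vdash$ at $v$ & markers $\vdash$ at $v \cdot \hat{s}$ and $s$ at $v \cdot \hat{s} x$ \\
3. & $q \in I \ssm \{\vdash\}$ at $v$ & marker $q$ at $v \cdot \hat{s} x$ \\
4. & $q \in I$ at $v$ & the $\hat{s}$-edge from $v \cdot x$, by $V = x \hat{s} x^{-1} \hat{s}^{-1}$ \\
5. & $q$ at $v$ & the $x$-edge from $v \cdot u$, by $V = u x u^{-1} x^{-1}$ \\
6. & $q \notin Q_0$ at $v$, $q'$ at $v \cdot x^{-1}$, $q''$ at $v \cdot x$ & marker $\delta(q',q,q'')$ at $v \cdot u$ \\
7. & $q \in Q_0$ at $v$, $q''$ at $v \cdot x$ & marker $\delta_0(q,q'')$ at $v \cdot u$ \\
8. & $\checkmark$ at $v$ & marker $\star$ at $v \cdot u^{-1}$ \\
9. & $\star$ at $v$, $q$ at $v \cdot u^{-1}$ & marker $\star$ at $v \cdot u^{-1}$ \\
10. & $\vdash$ at $v$, $\star$ at $v \cdot \hat{s}$ & the $z$-edge from $v \cdot \hat{s}$, by $V = \hat{s} z s^{-1} z^{-1}$
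\end{tabular}
\end{center}
In line 10, $s^{-1}$ is a letter from $P$.

We check conditions (1) and (2) of Definition~\ref{generated}. Each triple carries exactly one symbol from $Q$. By (A2), lines 1--4 fire only where $t=0$. By (A1), line 1 creates the markers at $[\varnothing,i,0]$ for $i \geq 1$. Line 2 creates the symbols at $[ws,0,0]$ and $[ws,1,0]$, and line 3 creates those at $[ws,i,0]$ for $i \geq 2$. Line 4 creates the $\hat{s}$-edges with $i \geq 1$, and line 5 creates the $x$-edges with $t \geq 1$.

By (A3), lines 6 and 7 create the symbols with $t \geq 1$. By (A4), line 8 creates $\star$ at $[w,0,t_w-1]$ for $w \in T$, and line 9 creates it at $[w,0,t]$ for $t < t_w-1$. Line 10 fires at $[w,0,0]$ exactly when $ws \in T$. In that case $w \in T$ too, and its word is read along the closed path
$$[w,0,0], \quad [ws,0,0], \quad \overline{w}s, \quad \overline{w}, \quad [w,0,0].$$
So line 10 creates the $z$-edges other than the one in the tree. In every case the word is read along a closed path, and every non-tree edge other than a seed is created exactly once.

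For condition (3), rank the non-tree edges in four successive groups.
\begin{itemize}
\item First come the $\hat{s}$-edges, and the markers other than $\star$, with $t=0$. Order them by the length of $w$, where $[w,i,0]$ is the initial vertex. For a given length, put the markers before the $\hat{s}$-edges, and order each kind by $i$.
\item Next come the $x$-edges and symbols with $t \geq 1$, ordered by $t$.
\item Next come the markers $\star$, ordered by $t_w - t$.
\item Last come the $z$-edges, ordered by the length of $w$.
\end{itemize}
This assigns ordinals to the non-tree edges. In each line of the table, the created edge is traversed once and is not a premise, and every other non-tree edge involved comes earlier.
\end{proof}

\begin{prop} \label{free case}
There is a hyperbolic group $G_0$, containing $P$ as a quasiconvex subgroup, with a free subgroup $F$ of rank six such that $\pi(F)$ is at finite Hausdorff distance from $\Sigma$.
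\end{prop}

\begin{proof}
Apply Proposition~\ref{hyperbolize} to $\Theta$. By (R1), $G_0$ is hyperbolic and $P$ is quasiconvex.

Let $f \in F \ssm \{1\}$, and let $\gamma$ be a geodesic word for $f$. Then $\gamma$ is a loop word, so it is not a single letter from $P$. Write $\gamma = p \gamma'$, where $p \in P$ is omitted if trivial and $\gamma'$ begins with a letter $\ell \in \A^{\pm 1}$. The only edges of $\Theta$ at vertices of $P$ are the $z$-edges ending in $\Sigma$. Hence $\ell = z^{-1}$ and $p \in \Sigma$.

In $G_0$, the last vertex in $P$ along the path from $1$ to $f$ labelled $\gamma$ is $p$. Indeed, $z \notin P$ by Proposition~\ref{hyperbolize}(i), and a prefix of $\gamma$ of length two or more is geodesic and so cannot represent an element of $P$. By (R4), $\pi(f)$ is uniformly close to $p$. Also $\pi(1) = 1 \in \Sigma$.

Conversely, let $p \in \Sigma$. The $z$-edge ending at $p$ starts at a vertex with marker $\vdash$. So $p \, z^{-1} a_{\vdash} \, z \, p^{-1}$, with $p^{\pm 1}$ omitted if $p=1$, is a loop word. It is reduced and has length at most $5$, so it is geodesic. By the above, it represents an element of $F$ whose projection is uniformly close to $p$.
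\end{proof}

\begin{proof}[Proof of Theorem~\ref{projection thm}]
For (a)$\implies$(c), we may assume that $\Sigma$ is itself coarsely connected and recursively enumerable, and that it contains $1$. Apply Proposition~\ref{free case} and then Lemma~\ref{amalgam}. By Lemma~\ref{same projection}, it makes no difference whether $\pi(F)$ is computed in $G_0$ or in $G$.

The implication (c)$\implies$(b) is immediate.

For (b)$\implies$(a), note that we can choose $\pi$ to be computable, by searching balls of increasing radius about $g$ for an element of $P$. Then $\pi(H)$ is recursively enumerable. It is coarsely connected, because $H$ is finitely generated, $\pi$ is coarsely Lipschitz, and $P$ is undistorted.
\end{proof}

\section{Wildness of limit sets} \label{wildness}

A set $C \subseteq [0,1]^N$ is \emph{effectively closed} if $C = [0,1]^N \ssm \bigcup_{j \geq 1} U_j$ for a recursive sequence of open boxes $U_j \subseteq \R^N$ with rational corners. Theorem~\ref{main} will follow from:

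\begin{prop} \label{isolate}
Let $C \subseteq [0,1]^N$ be non-empty and effectively closed, and let $H$ be a non-elementary hyperbolic group. There are a hyperbolic group $G$ containing $H$, and an embedding of $C$ in $\Lambda(H)$, with the following property. If $K$ is a non-degenerate component of $C$ and $\xi \in K$, then $\xi$ has a neighborhood $O$ in $\Lambda(H)$ such that every connected subset of $O$ containing $\xi$ lies in $K$.
\end{prop}

We begin by building a subset $\Omega$ of the upper half-space $\HH^{N+1} = \R^N \times (0,\infty)$ which accumulates on $C$. We identify $\R^N$ with $\R^N \times \{0\}$, and write $|\cdot|$ for the Euclidean norm.

Let $C_k$ be the union of the closed dyadic cubes of side $2^{-k}$ in $[0,1]^N$ that are not contained in $U_1 \cup \cdots \cup U_k$. Then $C_0 = [0,1]^N$, the $C_k$ are nested and computable, and $\bigcap_k C_k = C$. Distinct components of $C_k$ are at least $2^{-k}$ apart.

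Let $\lambda_1, \lambda_2, \ldots$ run periodically through the $N$ coordinate functions on $\R^N$ and their negatives. For each component $Z$ of $C_k$ with $k \geq 1$, let $e_k(Z)$ be the lexicographically first point of $Z$ at which $\lambda_k$ is maximal. It is a vertex of one of the cubes. Put $y_k = 2^{-k^2}$. Define $\Omega$ to be the union of
\begin{itemize}
\item the \emph{floors} $Z \times \{y_k\}$, for $k \geq 0$ and $Z$ a component of $C_k$, and
\item the \emph{ladders} $\{ e_k(Z) \} \times [y_k, y_{k-1}]$, for $k \geq 1$ and $Z$ a component of $C_k$.
\end{itemize}
Each ladder joins the floor of $Z$ to the floor of the component of $C_{k-1}$ containing $Z$. So $\Omega$ is path connected. Every point of $\Omega$ of height less than $y_{k-1}$ lies over $C_k$, and the set of points of $\partial \HH^{N+1}$ at which $\Omega$ accumulates is exactly $C$.

The next lemma says that the part of $\Omega$ at and below a low floor can be entered only by its ladder, even if jumps of bounded size are allowed.

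\begin{lemma} \label{ladder}
Given $R, \varepsilon > 0$, the following holds for all large $k$ and all components $Z$ of $C_k$. If $\alpha, \beta \in \Omega$ are at hyperbolic distance at most $R$, and $Z \times (0, y_k]$ contains $\alpha$ but not $\beta$, then $|\alpha - e_k(Z)| < \varepsilon$.
\end{lemma}

\begin{proof}
Since $\alpha$ has height at most $y_k$, both $|\alpha - \beta|$ and the height of $\beta$ are at most $e^R y_k$. For large $k$, this quantity is less than each of $y_{k-1}$, $2^{-k}$ and $\varepsilon/2$. The first bound shows that $\beta$ lies over $C_k$, and the second that it lies over $Z$. So the height of $\beta$ is strictly between $y_k$ and $y_{k-1}$, and $\beta$ is on the ladder of $Z$. The third bound now gives $|\alpha - e_k(Z)| < \varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{isolate}]
Let $P$ be a cocompact lattice in $\mathrm{Isom}(\HH^{N+1})$ given by matrices with algebraic entries. For instance, take the arithmetic lattice of the form $x_1^2 + \cdots + x_{N+1}^2 - \sqrt{2}\, x_0^2$ over $\mathbb{Z}[\sqrt{2}]$ \cite{Bor}. Let $o = (0,1) \in \HH^{N+1}$. The orbit map $p \mapsto po$ is a quasi-isometry, and it identifies $\partial P$ with $\R^N \cup \{\infty\}$. Choose an integer $D$ such that every point of $\HH^{N+1}$ is at distance less than $D$ from the orbit $Po$, and put
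$$\Sigma \ = \ \{ p \in P \mid d_{\HH^{N+1}}(po, \Omega) < D \}.$$
Then $\Sigma o$ is at finite Hausdorff distance from $\Omega$, so $\Sigma$ is coarsely connected. The set $\Omega$ is a recursive union of compact rational boxes, and the distance from $po$ to each box can be computed to any precision. So $\Sigma$ is recursively enumerable.

Let $G$ be given by Theorem~\ref{projection thm}(c). Then $\pi(H)o$ is at finite Hausdorff distance from $\Omega$. By Lemma~\ref{extension}, $\Lambda(H) \cap \partial P = C$. This is the required embedding.

Define $\varphi : \Lambda(H) \to \Omega \cup C$ to be the identity on $C$. For $\eta \notin C$, let $\varphi(\eta)$ be a point of $\Omega$ within a fixed distance of $\pi(\eta) o$. By Lemma~\ref{extension}:
\begin{enumerate}
\item[(i)] $\varphi$ is continuous at each point of $C$, for the Euclidean topology on $\Omega \cup C$;
\item[(ii)] there is $R$ such that each $\eta \in \Lambda(H) \ssm C$ has a neighborhood which $\varphi$ maps into the hyperbolic $R$-ball about $\varphi(\eta)$.
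\end{enumerate}

Let $K$ be a non-degenerate component of $C$, and let $\xi \in K$. Let $Z_k$ be the component of $C_k$ containing $K$. The intersection of the $Z_k$ is a connected subset of $C$, so it equals $K$.

The points $e_k(Z_k)$ do not converge to $\xi$. If they did, then $\xi$ would both maximize and minimize every coordinate function on $K$, and $K$ would be a point. So there are $\varepsilon > 0$ and an infinite set $J$ of indices such that $|e_k(Z_k) - \xi| > 2 \varepsilon$ for $k \in J$. Discard finitely many indices, so that Lemma~\ref{ladder} applies to $R$, $\varepsilon$ and every $k \in J$. By (i), there is an open neighborhood $O$ of $\xi$ in $\Lambda(H)$ such that $|\varphi(\eta) - \xi| < \varepsilon$ for all $\eta \in O$.

\emph{Claim.} For $k \in J$, the set $O_k = \{ \eta \in O \mid \varphi(\eta) \in Z_k \times [0,y_k] \}$ is open and closed in $O$.

We show that membership of $O_k$ is constant near each $\eta \in O$. Suppose first that $\eta \in C$, and let $Z$ be the component of $C_k$ containing it. All points of $\Omega \cup C$ sufficiently near $\eta$ lie in $Z \times [0,y_k]$. So by (i), membership of $O_k$ is constant near $\eta$.

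Suppose instead that $\eta \notin C$. If membership of $O_k$ is not constant near $\eta$, then (ii) gives points $\alpha, \beta \in \varphi(O) \cap \Omega$ at hyperbolic distance at most $R$ such that $Z_k \times (0,y_k]$ contains $\alpha$ but not $\beta$. By Lemma~\ref{ladder}, $|\alpha - e_k(Z_k)| < \varepsilon$. Since also $|\alpha - \xi| < \varepsilon$, this contradicts $k \in J$. The claim is proved.

A connected subset of $O$ containing $\xi$ therefore lies in every $O_k$ with $k \in J$. So $\varphi$ maps it into $\bigcap_{k \in J} Z_k \times [0,y_k] = K$. As $\varphi^{-1}(K) = K$, it lies in $K$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $n = 2d+1$. Let $B_1, B_2, \ldots$ be a recursive list of all open boxes in $\R^n$ with rational corners. Write the points of the middle-thirds Cantor set $\mathcal{C}$ as $c = \sum_{j \geq 1} 2 c_j 3^{-j}$, with $c_j \in \{0,1\}$. Define
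$$C \ = \ \{ (p,c) \in [0,1]^n \times \mathcal{C} \ \mid \ p \notin B_j \text{ whenever } c_j = 1 \}.$$
This set is non-empty and effectively closed in $[0,1]^{n+1}$. Indeed, it is obtained by removing the slabs over the gaps of $\mathcal{C}$, and the products of each $B_j$ with small open neighborhoods of those intervals in the $j$-th stage of the construction of $\mathcal{C}$ on which $c_j=1$. Apply Proposition~\ref{isolate} to $C$.

Let $K$ be a non-degenerate continuum of dimension at most $d$. By the Menger--N\"obeling theorem \cite[Chapter V]{HW}, we may assume $K \subseteq [0,1]^n$. Choose $c$ so that $c_j = 1$ exactly when $B_j \cap K = \emptyset$. The fiber of $C$ over $c$ is then $K \times \{c\}$. As $\mathcal{C}$ is totally disconnected, this fiber is a component of $C$. Identify it with $K$.

For any path $\sigma : [0,1] \to \Lambda(H)$, the set $\sigma^{-1}(K)$ is closed because $K$ is compact. It is open by Proposition~\ref{isolate}. So a path that meets $K$ lies in $K$. That is, $K$ is a union of path components of $\Lambda(H)$.

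If $K$ is path connected, it is a single path component. One-point path components also occur: take $K$ to be the pseudo-arc, a one-dimensional continuum containing no arc \cite{Nad}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{not lc}]
Apply Theorem~\ref{main} with $d=1$. By Lemma~\ref{connected}, $\Lambda(H)$ is a continuum. For each set of integers greater than $2$, there is a dendrite whose branch points have exactly those orders. These dendrites are pairwise non-homeomorphic, and each occurs as a path component. This proves (1), and shows that $\Lambda(H)$ is not path connected.

Peano continua are path connected, so $\Lambda(H)$ is not locally connected, and it is not a continuous image of a Peano continuum. Connected boundaries of hyperbolic groups are Peano continua \cite{BM, Bow1, Swa}, and (2) and (3) follow.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BR1} O.~Baker and T.~Riley, \emph{Cannon--Thurston maps do not always exist}, Forum Math. Sigma \textbf{1} (2013), e3.

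\bibitem{BR2} O.~Baker and T.~Riley, \emph{Cannon--Thurston maps, subgroup distortion, and hyperbolic hydra}, Groups Geom. Dyn. \textbf{14} (2020), 255--282.

\bibitem{BM} M.~Bestvina and G.~Mess, \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. \textbf{4} (1991), 469--481.

\bibitem{Bor} A.~Borel, \emph{Compact Clifford--Klein forms of symmetric spaces}, Topology \textbf{2} (1963), 111--122.

\bibitem{Bow1} B.~H. Bowditch, \emph{Connectedness properties of limit sets}, Trans. Amer. Math. Soc. \textbf{351} (1999), 3673--3686.

\bibitem{Bow2} B.~H. Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012), 1250016.

\bibitem{BDR} N.~Brady, W.~Dison and T.~Riley, \emph{Hyperbolic hydra}, Groups Geom. Dyn. \textbf{7} (2013), 961--976.

\bibitem{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

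\bibitem{CT} J.~W. Cannon and W.~P. Thurston, \emph{Group invariant Peano curves}, Geom. Topol. \textbf{11} (2007), 1315--1355.

\bibitem{Dah} F.~Dahmani, \emph{Combination of convergence groups}, Geom. Topol. \textbf{7} (2003), 933--963.

\bibitem{DGO} F.~Dahmani, V.~Guirardel and D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. \textbf{245} (2017), no.~1156.

\bibitem{DR} P.~Dani and T.~Riley, \emph{Fractional distortion in hyperbolic groups}, arXiv:2403.08645.

\bibitem{Dul} B.~Dular, \emph{A surface-group action on real-hyperbolic space with no Cannon--Thurston map}, arXiv:2611.03855.

\bibitem{HMS} R.~Halder, M.~Mj and P.~Sardar, \emph{Landing rays and ray Cannon--Thurston maps}, arXiv:2503.17815.

\bibitem{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension theory}, Princeton University Press, 1941.

\bibitem{Kap} I.~Kapovich, \emph{A non-quasiconvex subgroup of a hyperbolic group with an exotic limit set}, New York J. Math. \textbf{1} (1995), 184--195.

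\bibitem{LS} R.~C. Lyndon and P.~E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem{MO} Y.~Matsuda and S.~Oguni, \emph{On Cannon--Thurston maps for relatively hyperbolic groups}, J. Group Theory \textbf{17} (2014), 41--47.

\bibitem{MW} J.~P. McCammond and D.~T. Wise, \emph{Coherence, local quasiconvexity, and the perimeter of $2$-complexes}, Geom. Funct. Anal. \textbf{15} (2005), 859--927.

\bibitem{Mit1} M.~Mitra, \emph{Cannon--Thurston maps for hyperbolic group extensions}, Topology \textbf{37} (1998), 527--538.

\bibitem{Mit2} M.~Mitra, \emph{Cannon--Thurston maps for trees of hyperbolic metric spaces}, J. Differential Geom. \textbf{48} (1998), 135--164.

\bibitem{Mj} M.~Mj, \emph{Cannon--Thurston maps for surface groups}, Ann. of Math. (2) \textbf{179} (2014), 1--80.

\bibitem{Nad} S.~B. Nadler, Jr., \emph{Continuum theory: an introduction}, Marcel Dekker, 1992.

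\bibitem{Osin} D.~V. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. \textbf{179} (2006), no.~843.

\bibitem{Ray} R.~Ray, \emph{A real hyperbolic convex cocompact group with a free subgroup without Cannon--Thurston map and another free subgroup with proper conjugation}, arXiv:2612.12693.

\bibitem{Rips} E.~Rips, \emph{Subgroups of small cancellation groups}, Bull. London Math. Soc. \textbf{14} (1982), 45--47.

\bibitem{Sis} A.~Sisto, \emph{Projections and relative hyperbolicity}, Enseign. Math. (2) \textbf{59} (2013), 165--181. Numbering follows arXiv:1010.4552.

\bibitem{Sta} J.~R. Stallings, \emph{Topology of finite graphs}, Invent. Math. \textbf{71} (1983), 551--565.

\bibitem{Swa} G.~A. Swarup, \emph{On the cut point conjecture}, Electron. Res. Announc. Amer. Math. Soc. \textbf{2} (1996), 98--100.

\end{thebibliography}

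\end{document}
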